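\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\V}{\mathbf V}
\newcommand{\dd}{\mathrm d}
\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\muu}{\vec\mu}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}

\begin{document}

\title[The quasi-invariance threshold for the 3-$d$ NLW]{The sharp threshold for quasi-invariance of Gaussian measures under the cubic wave equation in three dimensions}
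\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gaussian measure with Cameron--Martin space $H^{s+1}(\T^3)\times H^s(\T^3)$ is shown to be quasi-invariant under the defocusing cubic wave equation for every $s>\frac12$, that is, whenever the random position is a function. This was previously known for $s>\frac52$. The result holds for every polynomial nonlinearity up to the blowup time. The threshold is sharp: at $s=\frac12$, and slightly below, the Wick ordered cubic equation transports the measure to a singular one. No weighted measure is used. Instead, the increment of the Cameron--Martin energy along the flow is estimated by Gaussian integration by parts in the initial data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
This paper concerns the defocusing cubic nonlinear wave equation (NLW)
\begin{equation}\label{NLW}
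\dt^2u-\Delta u+u^3=0
\end{equation}
on $\T^3=(\R/2\pi\Z)^3$. Write $\vec u=(u,\dt u)$, $\vec H^\sigma=H^\sigma\times H^{\sigma-1}$ and $\jb n=(1+|n|^2)^{1/2}$. Let $\muu_s$ be the law of
\begin{equation}\label{series}
\bigg(\sum_{n\in\Z^3}\frac{g_n}{\jb n^{s+1}}e^{in\cdot x},\ \sum_{n\in\Z^3}\frac{h_n}{\jb n^{s}}e^{in\cdot x}\bigg),
\end{equation}
where $g_n,h_n$ are standard complex Gaussians, independent except that $g_{-n}=\overline{g_n}$ and $h_{-n}=\overline{h_n}$. This measure lives on $\vec H^\sigma$ exactly when $\sigma<s-\frac12$. For $s>\frac12$, Burq and Tzvetkov \cite{BT} constructed a global flow $\Phi_{\rm NLW}$ for \eqref{NLW} on a set of full measure. For $s\le\frac12$, the first series in \eqref{series} is not a function and $u^3$ is undefined.

After the two-dimensional work \cite{OT}, Gunaratnam, Oh, Tzvetkov and Weber \cite{GOTW} proved that $\muu_s$ is quasi-invariant under \eqref{NLW} for even integers $s\ge4$. Sosoe, Trenberth and Xian \cite{STX} reached $s>\frac52$, which to our knowledge is the best earlier result. The problem of treating low values of $s>\frac12$, where the flow is only constructed probabilistically, is posed in \cite[Subsection 1.2]{GOTW}. We solve it in the whole range.

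\begin{theorem}\label{THM:1}
Let $s>\frac12$ and $t\in\R$. Then $\Phi_{\rm NLW}(t)_\#\muu_s$ and $\muu_s$ are mutually absolutely continuous.
\end{theorem}

The sign and degree of the nonlinearity matter only for global existence. Let $D=\jb\nabla$, let $f$ be any real polynomial, and consider
\begin{equation}\label{gen}
\dt^2u+D^2u+f(u)=0 .
\end{equation}
Equation \eqref{NLW} is the case $f(u)=u^3-u$. A \emph{free wave} is a solution of $(\dt^2+D^2)z=0$. Let $\mathcal X\subset\vec H^0$ be the set of data whose free wave is continuous on $\R\times\T^3$. It has full measure for $s>\frac12$. Each datum in $\mathcal X$ generates a unique maximal continuous solution of \eqref{gen}; see Subsection \ref{SS:lin}. Let $\DD_t$ be the set of data for which this solution exists up to and including time $t$, and let $\Phi(t):\DD_t\to\DD_{-t}$ be the flow.

\begin{theorem}\label{THM:2}
Let $s>\frac12$, $t\in\R$, and let $f$ be a real polynomial. Then $\Phi(t)_\#(\muu_s|_{\DD_t})$ and $\muu_s|_{\DD_{-t}}$ are mutually absolutely continuous.
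\end{theorem}

For $s\le\frac12$ the cubic equation has to be renormalized. Let $z$ be the free wave with data \eqref{series}, and let $Z_i=\wick{z^i}$ be its Wick powers. Given $\lambda\in\R$, a solution of the Wick ordered equation is $u=z+w$, where $\vec w(0)=0$ and
\begin{equation}\label{wick}
(\dt^2+D^2)w+Z_3+3Z_2w+3Z_1w^2+w^3+\lambda(z+w)=0 .
\end{equation}
Oh, Pocovnicu and Tzvetkov \cite{OPT} constructed local solutions of the Wick ordered equation for $\frac14<s\le\frac12$. The next result shows that quasi-invariance ends exactly at $s=\frac12$.

\begin{theorem}\label{THM:3}
There is an absolute constant $\eta>0$ with the following property. Let $\frac12-\frac\eta4<s\le\frac12$, $\lambda\in\R$ and $T>0$. Then there is a Borel set $\Sigma\subset\vec H^{-1}$ with $\muu_s(\Sigma)=1$ such that, for $\muu_s$-almost every datum, every solution of \eqref{wick} with $\vec w\in C([0,T];\vec H^{1-\eta})$ satisfies $\vec u(T)\notin\Sigma$.
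\end{theorem}

Solutions in this class exist almost surely for a positive time (Remark \ref{REM:LWP}). On the event that they reach time $T$, their law at time $T$ is thus singular with respect to $\muu_s$.

\subsection{Remarks and comments}
(i) Theorem \ref{THM:2} covers the Klein--Gordon equation, focusing equations and energy-supercritical powers. For powers $7,9,\dots$, local-in-time quasi-invariance was proved in \cite{STX} for $s>3$. For the defocusing quintic equation we obtain global quasi-invariance for $s>1$ (Remark \ref{REM:5}), compared with $s>\frac52$ in \cite{STX}.

\smallskip\noindent
(ii) The proofs in \cite{OT,GOTW,STX} follow the method of Tzvetkov \cite{Tz}, which rests on a modified energy and an estimate at a fixed time. We keep the truncation and the change of variables from that method, but estimate the energy increment over a whole time interval. This increment is the logarithm of the truncated density, as in \cite{DT}. The heuristic that its convergence governs quasi-invariance is discussed by Coe and Tolomeo \cite{CT}; see also \cite{Kn} for a qualitative approach. We only need it to be bounded in probability, by the argument behind Le Cam's first lemma on contiguity. We do not obtain $L^p$ bounds, $p>1$, on the density.

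\smallskip\noindent
(iii) The main step is to integrate by parts in the two Gaussian factors of highest frequency. This replaces them by independent copies, at the price of a few trace terms. The use of the Gaussian divergence in such problems goes back to Ramer \cite{Ra}, although his theorem does not apply here, since the nonlinear part of the flow is too rough. The fact that Wick ordering can be inserted without changing the equation was exploited in \cite{OT}. The lattice point count, and a cancellation related to \eqref{cancel} below, appear in the random data theory of wave equations \cite{GKO,Br}.

\smallskip\noindent
(iv) A transition from quasi-invariance to singularity was first found for the Szeg\H o equation \cite{CT}. Singularity for Schr\"odinger equations in high dimensions is studied in \cite{Co}. Our proof of Theorem \ref{THM:3} detects resonant four-wave interactions, and uses a random matrix bound in the spirit of \cite{Bo,DNY}. We do not treat the rest of the range $\frac14<s<\frac12$ of \cite{OPT}.

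\subsection{Organization}
Section \ref{S:tools} collects the tools. Section \ref{S:proof} derives Theorems \ref{THM:1} and \ref{THM:2} from a bound on the energy increment, which is proved in Section \ref{S:energy}. Theorem \ref{THM:3} is proved in Section \ref{S:sing}.

\section{Deterministic and probabilistic tools}\label{S:tools}

Fix $T>0$ and $I=[0,T]$. The torus carries normalized Lebesgue measure. An integral without a domain is over $I\times\T^3$. We write $L^p=L^p(I\times\T^3)$, $L^pX=L^p(I;X)$ and $\|y\|_{\EE^r}=\|\vec y\|_{L^\infty\vec H^r}$. Constants may depend on $s$, $T$ and the nonlinearity.

Let $\chi$ be smooth and radial, with $0\le\chi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For dyadic $K$, let $\pi_K$ have symbol $\chi_K=\chi(\cdot/K)$. Put $P_1=\pi_1$ and $P_K=\pi_K-\pi_{K/2}$, with symbol $p_K$. For a sign $\iota$, let $e_{n,\iota}=e^{i(n\cdot x+\iota t\jb n)}$. The free wave with data \eqref{series} is
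\begin{equation}\label{free}
\sum_{n,\iota}\jb n^{-s-1}g_{n,\iota}\,e_{n,\iota},\qquad g_{n,\pm}=\tfrac12(g_n\mp ih_n).
\end{equation}
The $g_{n,\iota}$ are orthogonal with variance $\frac12$. The free flow preserves $\muu_s$.

\subsection{Linear estimates and the local flow}\label{SS:lin}
Let $\I F(t)=\int_0^t D^{-1}\sin((t-t')D)F(t')\,dt'$. We use the energy estimate $\|\I F\|_{\EE^r}\les\|F\|_{L^1H^{r-1}}$ and the classical Strichartz estimates
\begin{equation}\label{Str}
\|e^{\pm itD}\phi\|_{L^qL^r}\les\|\phi\|_{H^{2/q}},\qquad \tfrac1q+\tfrac1r=\tfrac12,\quad q>2.
\end{equation}
We also have
\begin{equation}\label{Kir}
\|\I F(t)\|_{C^r}\les\int_0^t\|F(t')\|_{C^r}dt'\quad(r\ge0),\qquad \|\dt\I F\|_{L^\infty}\les\|F\|_{L^1C^1}.
\end{equation}
Indeed, by Kirchhoff's formula, the Duhamel operator $\I_0$ of $\dt^2-\Delta$ integrates in $t'$ the product of $t-t'$ and the mean of $F(t')$ over a sphere of radius $t-t'$. So \eqref{Kir} holds for $\I_0$. It follows for $\I$ from $\I F=\I_0(F-\I F)$ and Gronwall's inequality.

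By \eqref{Kir} and contraction, for each continuous free wave $z$ the equation $u=z-\I f(u)$ has a unique maximal continuous solution. It can be continued as long as it stays bounded. The free wave with data $\vec u(t)$ at time $t$ is $z(\tau)-\int_0^tD^{-1}\sin((\tau-t')D)f(u(t'))dt'$, which is continuous. Hence $\vec u(t)\in\mathcal X$. Give $\mathcal X$ the topology of locally uniform convergence of free waves. It is then a Polish space, continuously embedded in $\vec H^0$. The set $\DD_t$ is open, and $\Phi(t):\DD_t\to\DD_{-t}$ is a homeomorphism with inverse $\Phi(-t)$. In particular these sets and maps are Borel in $\vec H^0$.

\subsection{Oscillatory sums}
The following count is a version of one in \cite{Br}.

\begin{lemma}\label{LEM:count}
Let $N\ge2$, $k\in\Z^3$ and $\Omega=\iota\jb n+\iota'\jb m$. Put $\mathsf n(k)=N^2$ if $\iota=\iota'$, and $\mathsf n(k)=N^3/\jb k$ otherwise. Summing over $n+m=k$ with $|n|,|m|\les N$, we have, uniformly in $\tau\in\R$,
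\begin{equation}\label{count}
\sum\jb{\tau-\Omega}^{-1}\les\mathsf n(k)\log N,\qquad
\sum\Big|\int_Ie^{it\Omega}F(t)dt\Big|^2\les\mathsf n(k)\|F\|_{L^2(I)}^2 .
\end{equation}
For either choice of signs, $\mathsf n(k)$ may be replaced by $N^3/\jb k$.
\end{lemma}

\begin{proof}
We first show that $O(\mathsf n(k))$ pairs have $\Omega$ in a given unit interval. The unit cubes at such $n$ lie in the set of $|\xi|\les N$ for which $\iota r_1+\iota'r_2$ belongs to an interval of length $O(1)$, where $r_1=|\xi|$ and $r_2=|k-\xi|$. For $k\neq0$, the volume element is $2\pi r_1r_2|k|^{-1}dr_1dr_2$ on $|r_1-r_2|\le|k|\le r_1+r_2\les N$. The volume is therefore $O(N^2)$ for equal signs and $O(N^3/|k|)$ for opposite signs. The case $k=0$ is immediate.

The first bound follows because $|\Omega|\les N$. For the second, Sobolev's inequality on unit intervals and Plancherel's theorem give $\sum_{j\in\Z}\sup_{[j,j+1]}|\widehat{1_IF}|^2\les\|F\|_{L^2(I)}^2$. The last assertion holds since $|k|\les N$ whenever the sum is nonempty.
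\end{proof}

For a finite sum $\K=\sum_jc_je^{i(k_j\cdot x+t\Omega_j)}$, define
\[
[V,\K,W]=\int V(t)\int_0^t\K(t-t')*W(t')\,dt',\qquad
\mathsf m(k)=\sup_\tau\sum_{j:\,k_j=k}\frac{|c_j|}{\jb{\tau-\Omega_j}} .
\]
The space-time Fourier transform of $1_I\K$ is $O(\mathsf m(k))$. Hence
\begin{equation}\label{conv}
|[V,\K,W]|\les\|\mathsf m(k)\widehat V(t,-k)\|_{L^2_t\ell^2_k}\|W\|_{L^2}.
\end{equation}

\subsection{Gaussian calculus}
All $L^p$ norms, $2\le p<\infty$, are equivalent on Hilbert space valued Gaussian polynomials of bounded degree, with constants independent of the dimension. With Sobolev's inequality this gives a standard consequence. Suppose that a random field $F$ is such a polynomial, and that $F$ and $K^{-1}\nabla_{t,x}F$ have second moments at most $a^2$ at each point. Then
\begin{equation}\label{sup}
(\E\|F\|_{L^\infty}^p)^{1/p}\les_{p,\eps}K^\eps a\qquad\text{for all }\eps>0,\ p<\infty .
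\end{equation}

Let $g$ be a standard Gaussian vector in a finite-dimensional real space. Let $g',g''$ be standard Gaussian vectors in a subspace, independent of each other and of $g$. We write $\E',\E''$ for the expectations in $g',g''$, and $\dd$ for the differential in $g$. For a function $F(g,g',g'')$, smooth in $g$, with values in a normed space $X$, the notation
\[
F=\OO_X(a)\quad\text{means}\quad
\big(\E\|\dd^jF[g_1,\dots,g_j]\|_X^p\big)^{1/p}\le C_{j,p}\,a\quad\text{for all }j\ge0,\ p<\infty.
\]
Here $g_1,g_2,\dots$ are further independent copies of $g$. The constants must not depend on the dimension or on any frequency parameter. We omit $X$ for scalars. These bounds are preserved by $\E'$ and $\E''$. By the Leibniz rule and H\"older's inequality, they multiply under bounded multilinear maps.

If $F$ is linear in $g'$, its divergence is
\begin{equation}\label{div}
\delta'F=F|_{g'=g}-\E'\,\dd F[g'],
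\end{equation}
where $g$ is projected to the subspace in the first term. We define $\delta''$ in the same way.

\begin{lemma}\label{LEM:div}
Let $X$ be a Hilbert space. If $F=\OO_X(a)$ is linear in $g'$, then $\delta'F=\OO_X(a)$.
\end{lemma}

\begin{proof}
Meyer's inequalities \cite[Proposition 1.5.7]{Nu} state that the divergence is bounded from the Malliavin--Sobolev space $\mathbb D^{j+1,p}(\mathfrak H\otimes X)$ to $\mathbb D^{j,p}(X)$ for $1<p<\infty$, where $\mathfrak H$ is the underlying Hilbert space. These spaces use the Hilbert--Schmidt norms of the derivatives. The Hilbert--Schmidt norm of a multilinear map is equivalent to the $L^p$ norm of its value at independent standard Gaussian vectors. Apply this with $g''$ fixed, and then integrate in $g''$.
\end{proof}

\section{Proof of Theorems \ref{THM:1} and \ref{THM:2}}\label{S:proof}

\subsection{Truncated dynamics and the key estimate}
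Let $s>\frac12$, $\mathfrak f\in C_c^\infty(\R)$, and let $M$ be dyadic. Denote by $\Phi_M$ the flow of
\[
\dt^2U+D^2U+\pi_M\mathfrak f(\pi_MU)=0 ,
\]
and put $u_M=\pi_MU$. The modes $|n|\le2M$ solve a Hamiltonian ODE with bounded nonlinearity, so their flow is global and preserves Lebesgue measure. The other modes evolve freely, which preserves their Gaussian law. Let
\[
H_M(u,v)=\frac12\sum_{|n|\le2M}\big(\jb n^{2s+2}|\widehat u(n)|^2+\jb n^{2s}|\widehat v(n)|^2\big).
\]
Differentiating in time gives
\begin{equation}\label{incr}
\Delta_M:=H_M\circ\Phi_M(T)-H_M=-\int D^{2s}\dt u_M\cdot\mathfrak f(u_M).
\end{equation}
A change of variables gives, for every Borel set $O$,
\begin{equation}\label{cov}
\muu_s(O)=\int_{\Phi_M(T)^{-1}O}e^{-\Delta_M}d\muu_s .
\end{equation}

\begin{proposition}[Energy increment estimate]\label{PROP:key}
Let $s>\frac12$, $\mathfrak f\in C_c^\infty(\R)$ and $p<\infty$. For every polynomial $f$,
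\[
\sup_M\Big\|\int D^{2s}\dt u_M\cdot f(u_M)\Big\|_{L^p(\muu_s)}<\infty .
\]
\end{proposition}

No relation between $\mathfrak f$ and $f$ is assumed. This lets us combine bounded coefficients in the equation with the algebra of polynomials in the functional.

\subsection{Proof of Theorem \ref{THM:2}}
Let $\DD_{T,R}$ be the set of data in $\DD_T$ whose solution satisfies $\|u\|_{L^\infty}<R$. Choose $\mathfrak f=f$ on $[-R,R]$. For such data, with free wave $z$,
\[
u=z-\I\mathfrak f(u),\qquad u_M=\pi_Mz-\pi_M^2\I\mathfrak f(u_M).
\]
The operators $\pi_M$ are uniformly bounded on $C(\T^3)$ and converge strongly to the identity. By \eqref{Kir} and Gronwall's inequality, $u_M\to u$ uniformly. It follows that $\Phi_M(T)\to\Phi(T)$ in $\vec H^0$, pointwise on $\DD_{T,R}$.

Let $O\subset\vec H^0$ be open and $L>0$. On the event $\|u_M\|_{L^\infty}<R$, we may replace $\mathfrak f$ by $f$ in \eqref{incr}. Fatou's lemma, Proposition \ref{PROP:key} and \eqref{cov} then give
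\begin{align*}
\muu_s\big(\DD_{T,R}\cap\Phi(T)^{-1}O\big)
&\le\liminf_{M\to\infty}\muu_s\big(\{\|u_M\|_{L^\infty}<R\}\cap\Phi_M(T)^{-1}O\big)\\
&\le C_RL^{-1}+e^L\muu_s(O).
\end{align*}
A null set $A$ is contained in open sets of arbitrarily small measure. Thus $\DD_{T,R}\cap\Phi(T)^{-1}A$ has measure at most $C_R/L$ for every $L$, and so is null. Letting $R\to\infty$ gives $\Phi(T)_\#(\muu_s|_{\DD_T})\ll\muu_s|_{\DD_{-T}}$. The symmetry $(u,v)\mapsto(u,-v)$ gives the same for $-T$. Since $\Phi(-T)=\Phi(T)^{-1}$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{THM:1}}
It remains to show that $\muu_s(\DD_t)=1$ for $f(u)=u^3-u$. Fix $0<\sigma<\sigma'<\min(s-\frac12,1)$. Almost surely, $z\in L^\infty_{\rm loc}(\R;C^{\sigma'})$. Suppose that $u=z+w$ has a finite maximal time $T_+$. On compact subintervals of $[0,T_+)$, the function $f(u)$ is bounded. Hence $\vec w$ is continuous in $\vec H^1$, and then in $\vec H^{1+\sigma}$.

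We start with the energy argument of \cite{BT}. We have
\[
\dt^2w-\Delta w+w^3=z+w^3-(z+w)^3=O(1+w^2).
\]
So $E=\int_{\T^3}\frac12|\nabla_{t,x}w|^2+\frac14w^4$ satisfies $E'\les1+E$, and $u$ is bounded in $L^6(\T^3)$ on $[0,T_+)$. The fractional Leibniz rule and the Besov embedding give
\[
\|f(u)\|_{H^\sigma}\les(1+\|u\|_{L^6_x}^2)\|u\|_{B^\sigma_{6,2}}\les1+\|w\|_{H^{1+\sigma}} .
\]
By Gronwall's inequality, $f(u)$ is bounded in $H^\sigma$. By \eqref{Str} with $q$ close to $2$ and Sobolev's inequality, $u\in L^2([0,T_+);L^\infty_x)$. Finally $\|f(u)\|_{L^\infty_x}\le(1+\|u\|_{L^\infty_x}^2)\|u\|_{L^\infty_x}$, so \eqref{Kir} and Gronwall's inequality show that $u$ is bounded on $[0,T_+)$. This is a contradiction. Negative times are symmetric. Our solution agrees with that of \cite{BT} by uniqueness in the class $\vec z+C(\R;\vec H^1)$. \qed

\begin{remark}\label{REM:5}
For the defocusing quintic wave equation and $s>1$, almost every datum generates a global solution in $L^5_{\rm loc}L^{10}$ \cite{OP}. It agrees with ours on $[0,T_+)$ by uniqueness in that class. If $T_+<\infty$, Strichartz estimates give $u\in L^4([0,T_+);L^{12}_x)$. Take $\sigma>\frac12$ above and use $\|u^5\|_{H^\sigma}\les\|u\|_{L^{12}_x}^4\|u\|_{B^\sigma_{6,2}}$. Then $w$ stays bounded in $H^{1+\sigma}\subset L^\infty_x$, a contradiction. So Theorem \ref{THM:1} holds for the quintic equation when $s>1$.
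\end{remark}

\section{The energy increment estimate}\label{S:energy}

We now prove Proposition \ref{PROP:key}. All bounds are uniform in $M$. Set
\[
\alpha=s-\tfrac12,\qquad\eps=\tfrac1{10}\min(\alpha,1),\qquad\gamma=\alpha-\eps,\qquad\beta=\min(\gamma,1)\ge9\eps .
\]
Note that $2s+1=2+2\alpha$. In this section $u=u_M$, and $z$ is $\pi_M$ applied to \eqref{free}. Then
\[
u=z+w,\qquad w=-\J\mathfrak f(u),\qquad\J=\pi_M^2\I .
\]
These are smooth functions of the vector $g$ of normalized real coordinates of $(g_n,h_n)_{|n|\le2M}$. Put $W=\mathfrak f'(u)$, $W_1=\mathfrak f''(u)$ and $A=D^{2s}\dt$.

\subsection{Regularity of the solution and of its derivatives}

\begin{lemma}\label{LEM:reg}
We have $u,W,W_1=\OO_{L^\infty}(1)$ and $w=\OO_{\EE^{1+\gamma}}(1)$. Moreover $P_Ku$ and $K^{-1}\nabla_{t,x}P_Ku$ are $\OO_{L^\infty}(K^{-\gamma})$, and the same holds for $z$.
\end{lemma}

\begin{proof}
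Fix a non-integer $\gamma_1\in(\gamma,\alpha)$. The bounds on $z$, and $z=\OO_{L^\infty C^{\gamma_1}}(1)$, follow from \eqref{sup}. We bound the moments of $\dd^ju=\dd^jz-\J\dd^j(\mathfrak f(u))$ by induction on $j$. For each $j$, we proceed through the spaces $X=C^0,C^1,\dots,C^{\lfloor\gamma_1\rfloor},C^{\gamma_1}$. At each stage the chain rule gives
\[
\|\dd^j(\mathfrak f(u))\|_X\le C\|\dd^ju\|_X+\Xi .
\]
Here $C$ is deterministic, because $\mathfrak f'$ is bounded, and $\Xi$ is a polynomial in norms estimated at earlier stages. By \eqref{Kir} and Gronwall's inequality, $u$ and $\mathfrak f(u)$ are $\OO_{L^\infty C^{\gamma_1}}(1)$. The remaining claims follow from the chain rule, the embedding $C^{\gamma_1}\subset H^\gamma$, the energy estimate, and the second bound in \eqref{Kir} applied to $P_K\mathfrak f(u)$.
\end{proof}

A \emph{leg} of scale $K$ and weight $\theta\in(0,1]$ is either the operator $Q=\theta K^{-2s-1}AP_K$, or $Q=P_K$ with $\theta=1$. For every leg and every $r$,
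\begin{equation}\label{leg}
Qu=\OO_{L^\infty}(\theta K^{-\gamma}),\qquad\|Qy\|_{L^\infty L^2}\les\theta K^{-r}\|y\|_{\EE^r}.
\end{equation}

Let $\mathcal R$ be a symmetric set of frequencies with $\jb n\sim K$. Let $g',g''$ be independent standard Gaussian vectors in the coordinates belonging to $\mathcal R$. Define
\[
z'=\dd z[g'],\qquad w'=\dd w[g'],\qquad w^{(2)}=\dd^2w[g',g''],
\]
and define $z'',w''$ using $g''$. Thus $z'$ and $z''$ are independent copies of the part of $z$ with frequencies in $\mathcal R$. We have $z'=\OO_{\EE^0}(K^{-\alpha})$, and $z',Qz'=\OO_{L^\infty}(K^{-\gamma})$ for every leg $Q$.

\begin{lemma}\label{LEM:resp}
\textup{(i)} Let $\zeta=z'$, or $\zeta=\theta^{-1}Qz'$ for a leg $Q$. If $F=\OO_{L^2}(a)$ does not depend on $g'$, then
\[
\int\zeta F=\OO(K^{-\frac32-\alpha}a),\qquad\zeta F=\OO_{L^2H^{-1}}(K^{-1-\alpha}a).
\]
\textup{(ii)} We have $w'=\OO_{\EE^0}(K^{-1-\alpha})$. Moreover,
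\[
w'=-\J(Wz')+\rho_1,\qquad w^{(2)}=-\J(W_1z'z'')+\rho_2,\qquad\rho_1,\rho_2=\OO_{\EE^1}(K^{-1-\alpha}).
\]
\end{lemma}

\begin{proof}
(i) The Fourier coefficients of $\zeta(t)$ are orthogonal, with variance $O(K^{-3-2\alpha})$. Therefore $\E'|\int\zeta F|^2\les K^{-3-2\alpha}\|F\|_{L^2}^2$, and
\[
\E'\|\zeta F(t)\|_{H^{-1}}^2\les K^{-3-2\alpha}\sum_\ell|\widehat F(t,\ell)|^2\sum_{|n|\les K}\jb{n+\ell}^{-2}\les K^{-2-2\alpha}\|F(t)\|_{L^2_x}^2 .
\]
Use the equivalence of moments in $g'$, and apply the same bounds to each $\dd^jF$.

(ii) Suppose that $y=-\J(Wy)+y_0$ with $y_0=\OO_X(a)$, where $X=\EE^0$ or $L^\infty$. Then $y=\OO_X(a)$. This follows by differentiating in $g$ and using Gronwall's inequality inductively, since $|W|\le\|\mathfrak f'\|_\infty$.

Now $w'=-\J(Ww')-\J(Wz')$. By (i), $w'=\OO_{\EE^0}(K^{-1-\alpha})$, and also $w'=\OO_{L^\infty}(1)$. The energy estimate bounds $\rho_1=-\J(Ww')$. Next,
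\[
w^{(2)}=-\J(W_1z'z'')-\J\big(Ww^{(2)}+W_1(z'w''+w'z''+w'w'')\big).
\]
By (i), $W_1z'z''=\OO_{L^2H^{-1}}(K^{-1-\alpha})$. The last three products are $\OO_{L^2}(K^{-1-\alpha})$. Hence $w^{(2)}=\OO_{\EE^0}(K^{-1-\alpha})$, and the energy estimate bounds $\rho_2$.
\end{proof}

\subsection{Wick ordering and dyadic decomposition}
For legs $Q_i$, let $c_{ij}=\E[Q_iz\,Q_jz]$. These are bounded constants, independent of $(t,x)$. They vanish if exactly one of the two legs contains $A$. Consider a product of factors $x_i$, each equal to $Q_iu$ or $Q_iz$. Its Wick product is the polynomial in the $x_i$ defined by $\wick1=1$ and
\[
\wick{x_0R}=x_0\,\wick R-\sum_ic_{0i}\,\wick{R_i},
\]
where $R_i$ is $R$ with $x_i$ omitted. It is symmetric, and $\partial_{x_i}\wick R=\wick{R_i}$. It also satisfies $\wick{(Q_0u)R}=\wick{(Q_0z)R}+Q_0w\,\wick R$.

Suppose that $\mathcal R$ contains the frequency support of $Q_0$, and let $G$ be a smooth function of $g$. Then
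\begin{equation}\label{IBP}
\wick{(Q_0z)R}\,G=\delta'\big(Q_0z'\,\wick R\,G\big)+\E'\Big[Q_0z'\Big(\wick R\,\dd G[g']+G\sum_iQ_iw'\,\wick{R_i}\Big)\Big],
\end{equation}
where the sum runs over the factors of $R$ of the form $Q_iu$. This follows from \eqref{div}: the terms $\E'[Q_0z'\,Q_iz']=c_{0i}$ cancel the contractions in the Wick product.

Since $\E z^2$ is bounded uniformly in $M$, the polynomial $f$ is a combination, with bounded coefficients, of Hermite polynomials $H_\nu(\cdot\,;\E z^2)$. The term $\nu=0$ contributes $\int Au=\widehat u(T,0)-\widehat u(0,0)=\OO(1)$. For $\nu\ge1$, multilinearity and symmetry give
\[
\int Au\cdot H_\nu(u;\E z^2)=\frac1{\nu+1}\sum_{N_0,\dots,N_\nu}\ \sum_{j=0}^\nu\int\wick{AP_{N_j}u\prod_{i\ne j}P_{N_i}u}.
\]
The inner sum is symmetric in the scales, so we may assume $N:=N_0\ge N_1\ge\dots\ge N_\nu$. There are $O((1+\log N)^\nu)$ such choices for each $N$. It therefore suffices to prove that the inner sum is $\OO(N^{-\eps})$. By \eqref{leg} we may take $N$ large. If $N_1<N/(4\nu)$, the integrals vanish because of the frequency supports. So we assume $N_1\sim N$.

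We group the terms $j=0,1$ together and take each $j\ge2$ separately. Each resulting expression has the form
\[
N^{2+2\alpha}\int\wick{B(u,u)V},\qquad V=\prod_{i=2}^\nu Q_iu,
\]
and is of one of two types.

\smallskip\noindent
\emph{Type I.} $B(y_1,y_2)$ is the symmetrization of $N^{-2s-1}(AP_{N_0}y_1\,P_{N_1}y_2+P_{N_0}y_1\,AP_{N_1}y_2)$, and $Q_i=P_{N_i}$ for all $i\ge2$.

\smallskip\noindent
\emph{Type II.} $B(y_1,y_2)$ is the symmetrization of $P_{N_0}y_1\,P_{N_1}y_2$. One of the $Q_i$ is $N^{-2s-1}AP_{N_i}$, and the others are $P_{N_i}$.

\smallskip
In both cases $B$ is a combination of products $Q_0y_1\,Q_1y_2$ of legs of scale $\sim N$. Its symbol is given by $B(e_{n,\iota},e_{m,\iota'})=b\,e_{n,\iota}e_{m,\iota'}$, where
\[
b=i\varphi\psi\ \ \text{(Type I)},\qquad b=\varphi\ \ \text{(Type II)},\qquad
\psi=\frac{\iota\jb n^{2s+1}+\iota'\jb m^{2s+1}}{N^{2s+1}},
\]
and $\varphi=\frac12(p_{N_0}(n)p_{N_1}(m)+p_{N_1}(n)p_{N_0}(m))$. On the support of $\varphi$,
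\begin{equation}\label{psi}
|\psi|\les1,\qquad\text{and}\qquad|\psi|\les|n+m|/N\quad\text{if }\iota\ne\iota' .
\end{equation}
Let $\V=\wick V$. Let $\V_i$ and $\V_{ij}$ be the Wick products with the indicated factors omitted. All of these are $\OO_{L^\infty}(1)$.

\begin{lemma}\label{LEM:V}
For Type I, $\nabla_{t,x}\V=\OO_{L^\infty}(N^{1-\beta})$. For Type II, $\V=\OO_{L^\infty}(N^{-\gamma})$ and $\V=\OO_{L^2H^{-1}}(N^{-1-\gamma})$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{LEM:reg}. For Type II, let $Q_j$ be the leg containing $A$. It has scale $K\le N$ and weight $\theta=(K/N)^{2s+1}$. Its contractions vanish, so $\V=Q_ju\,\V_j=\OO_{L^\infty}(\theta K^{-\gamma})$. Now apply \eqref{IBP} with $\mathcal R$ the support of $p_K$:
\[
\V=Q_jw\,\V_j+\delta'(Q_jz'\,\V_j)+\sum_{i\ne j}\E'[Q_jz'\,Q_iw'\,\V_{ij}].
\]
By \eqref{leg} and Lemmas \ref{LEM:div}, \ref{LEM:reg} and \ref{LEM:resp}, each term is $\OO_{L^2H^{-1}}(\theta K^{-1-\gamma})$. Both claims follow since $2s+1\ge1+\gamma$.
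\end{proof}

\begin{lemma}\label{LEM:comm}
If $y_1=\OO_{\EE^{r_1}}(1)$ and $y_2=\OO_{\EE^{r_2}}(1)$, then $\int B(y_1,y_2)\V=\OO(N^{-\beta-r_1-r_2})$.
\end{lemma}

\begin{proof}
For Type II, use H\"older's inequality and Lemma \ref{LEM:V}. For Type I, we may assume that $y_1,y_2$ have frequency $\sim N$. Then
\[
\int(Ay_1\,y_2+y_1Ay_2)\V=\int\dt(D^{2s}y_1\,y_2)\V+\int\dt y_2\,[D^{2s},\V]y_1 .
\]
Integrate the first term by parts in time. In the second, $D^{2s}$ may be cut off smoothly to frequencies $\sim N$. Its kernel then has first moment $O(N^{2s-1})$, so the commutator has norm $O(N^{2s-1}\|\nabla\V\|_{L^\infty})$ on $L^2_x$. Both terms are bounded by a constant times
\[
N^{2s-r_1-r_2}\big(\|\V\|_{L^\infty}+\|\nabla_{t,x}\V\|_{L^\infty}\big)\|y_1\|_{\EE^{r_1}}\|y_2\|_{\EE^{r_2}} .
\]
Divide by $N^{2s+1}$ and use Lemma \ref{LEM:V}.
\end{proof}

\subsection{Gaussian integration by parts}
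From now on, $\mathcal R=\{N_1/2\le|n|\le2N\}$, so Lemma \ref{LEM:resp} holds with $K=N$. Substitute $u=z+w$ in $B$, leaving $V$ unchanged:
\[
\wick{B(u,u)V}=B(w,w)\V+2\,\wick{B(z,w)V}+\wick{B(z,z)V}.
\]
Here $w$ stands outside the Wick product. Apply \eqref{IBP} once to the second term and twice to the third. We obtain
\[
\int\wick{B(u,u)V}=T_1+2T_2+2T_3+2T_4+T_5+T_6+2T_7+T_8,
\]
where
\begin{align*}
T_1&=\int B(w,w)\V, & T_2&=\delta'\int B(z',w)\V,\\
T_3&=\sum_i\E'\int B(z',w)\,Q_iw'\,\V_i, & T_4&=\sum_i\delta'\E''\int B(z',z'')\,Q_iw''\,\V_i,\\
T_5&=\sum_{i\ne j}\E'\E''\int B(z',z'')\,Q_iw'\,Q_jw''\,\V_{ij}, & T_6&=\delta'\delta''\int B(z',z'')\V,\\
T_7&=\E'\int B(z',w')\V, & T_8&=\sum_i\E'\E''\int B(z',z'')\,Q_iw^{(2)}\,\V_i .
\end{align*}
We must show that each $N^{2+2\alpha}T_j$ is $\OO(N^{-\eps})$.

The first five terms need no oscillation. For the legs in $B$ we have $Qw=\OO_{L^\infty L^2}(N^{-1-\gamma})$ and $Qz'=\OO_{L^\infty}(N^{-\gamma})$. For all legs, $Q_iw'=\OO_{L^\infty L^2}(N^{-1-\alpha})$. Use Lemma \ref{LEM:comm} for $T_1$, Lemmas \ref{LEM:div} and \ref{LEM:resp}(i) for $T_2$ and $T_4$, and H\"older's inequality for $T_3$ and $T_5$. This gives $N^{2+2\alpha}T_j=\OO(N^{a_j})$ with
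\begin{align*}
a_1&=2+2\alpha-\beta-2(1+\gamma)=-\beta+2\eps,\\
a_2&=2+2\alpha-(\tfrac32+\alpha)-(1+\gamma)=-\tfrac12+\eps,\\
a_3&=2+2\alpha-\gamma-(1+\gamma)-(1+\alpha)=-\alpha+2\eps,\\
a_4&=2+2\alpha-(\tfrac32+\alpha)-\gamma-(1+\alpha)=-\tfrac12-\gamma,\\
a_5&=2+2\alpha-2\gamma-2(1+\alpha)=-2\gamma .
\end{align*}
All of these are at most $-\eps$.

\subsection{The oscillatory terms}
Below, $k=n+m$ and $\Omega=\iota\jb n+\iota'\jb m$, with $|n|,|m|\sim N$. The covariance of $z$ and the kernel of $\J$ are
\[
\mathsf C=\sum_{n,\iota}\frac{\chi_M(n)^2}{2\jb n^{2s+2}}e_{n,\iota},\qquad
\mathsf G=\sum_{m,\iota'}\frac{\iota'\chi_M(m)^2}{2i\jb m}e_{m,\iota'} .
\]
Since $\mathsf G$ vanishes at $t=0$, the kernel of $Q\J$ is $Q\mathsf G$ for every leg $Q$.

\medskip\noindent
$\bullet$ \textbf{The term $T_6$.} For $F$ independent of $g'$ and $g''$, orthogonality gives
\begin{equation}\label{T6}
\E'\E''\Big|N^{2s+1}\int B(z',z'')F\Big|^2\les N^{-2}\sum_{n,m,\iota,\iota'}|b|^2\Big|\int_Ie^{it\Omega}\widehat F(t,-k)dt\Big|^2 .
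\end{equation}
For Type II, \eqref{count} bounds the right side by $N\|F\|_{L^2H^{-1/2}}^2\le N\|F\|_{L^2}\|F\|_{L^2H^{-1}}$.

For Type I and $\iota\ne\iota'$, \eqref{psi} and \eqref{count} give $N^{-1}\|F\|_{L^2H^{1/2}}^2\le N^{-1}\|F\|_{L^2}\|F\|_{L^2H^1}$.

For Type I and $\iota=\iota'$, we have $|\Omega|\sim N$ and integrate by parts in time. Use the trivial count $N^3$ for the boundary terms and \eqref{count} for the integral. This gives $N^{-1}\|F\|_{L^\infty L^2}^2+N^{-2}\|\dt F\|_{L^2}^2$.

Apply these bounds to $F=\dd^j\V$, and use Lemma \ref{LEM:V} and the equivalence of moments in $(g',g'')$. Two applications of Lemma \ref{LEM:div} yield $N^{2+2\alpha}T_6=\OO(N^{-\beta/2})$.

\medskip\noindent
$\bullet$ \textbf{The term $T_7$.} Write $w'=-\J(Wz')+\rho_1$. By Lemma \ref{LEM:comm} with $(r_1,r_2)=(0,1)$, the contribution of $\rho_1$ to $N^{2+2\alpha}T_7$ is
\[
\OO\big(N^{2+2\alpha}N^{-\beta-1}N^{-\alpha}N^{-1-\alpha}\big)=\OO(N^{-\beta}).
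\]
Neither $W$ nor $\V$ depends on $g'$. The remaining contribution is therefore $-[\V,\K,W]$, with $\K=N^{2s+1}B(\mathsf C,\mathsf G)$. We symmetrize under $(n,\iota)\leftrightarrow(m,\iota')$, using
\begin{equation}\label{cancel}
\frac{\iota'}{\jb n^{2s+2}\jb m}+\frac{\iota}{\jb m^{2s+2}\jb n}=\frac{N^{2s+1}\psi}{(\jb n\jb m)^{2s+2}} .
\end{equation}
This produces an additional factor $\psi$:
\[
\K=\sum_{n,m,\iota,\iota'}c\,e^{i(k\cdot x+t\Omega)},\qquad
c=\frac{N^{4s+2}\chi_M(n)^2\chi_M(m)^2}{8i(\jb n\jb m)^{2s+2}}\,b\,\psi,\qquad|c|\les N^{-2}|b\psi| .
\]

For Type II, \eqref{psi} and \eqref{count} give $\mathsf m(k)\les\log N$. By \eqref{conv} and Lemma \ref{LEM:V}, the contribution is $\OO(N^{-\gamma}\log N)$.

For Type I and $\iota\ne\iota'$, we have $|c|\les N^{-4}|k|^2$. Hence $\mathsf m(k)\les N^{-1}|k|\log N$, and the contribution is $\OO(N^{-\beta}\log N)$.

For Type I and $\iota=\iota'$, the coefficient $c$ is the same for both signs, because it contains $\psi^2$. This part of $\K$ thus equals $\dt\K_1$, where
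\[
\K_1=\sum_{n,m}2c\,\frac{\sin(t(\jb n+\jb m))}{\jb n+\jb m}e^{ik\cdot x}.
\]
The kernel $\K_1$ vanishes at $t=0$ and has coefficients $O(N^{-3})$. Integration by parts in $t$ gives
\[
[\V,\dt\K_1,W]=\int_{\T^3}\V(T)\int_I\K_1(T-t')*W(t')\,dt'\,dx-[\dt\V,\K_1,W].
\]
For $\K_1$ we have $\mathsf m(k)\les N^{-1}\log N$, so the last term is $\OO(N^{-\beta}\log N)$. By Cauchy--Schwarz in $(n,m)$ and \eqref{count}, the boundary term is at most a constant times
\[
N^{-3}\cdot N^{3/2}\|\V(T)\|_{L^2_x}\cdot N\|W\|_{L^2}.
\]
It is therefore $\OO(N^{-1/2})$.

\medskip\noindent
$\bullet$ \textbf{The term $T_8$.} Write $w^{(2)}=-\J(W_1z'z'')+\rho_2$. Lemma \ref{LEM:resp} gives
\[
B(z',z'')\V_i=\OO_{L^2H^{-1}}(N^{-1-\alpha-\gamma}),\qquad Q_i\rho_2=\OO_{L^\infty H^1}(N^{-1-\alpha}).
\]
So $\rho_2$ contributes $\OO(N^{-\gamma})$ to $N^{2+2\alpha}T_8$. The remaining contribution is a sum of terms $-[\V_i,\K,W_1]$, with $\K=N^{2s+1}B(\mathsf C,\mathsf C)\,Q_i\mathsf G$. This kernel is a combination of products $e_{n,\iota}e_{m,\iota'}e_{\ell,\iota''}$ with $|\ell|\les N$ and coefficients $O(N^{-4-2\alpha}\jb\ell^{-1})$. Apply \eqref{count} for each fixed $\ell$, and then Cauchy--Schwarz in $\ell$. For every total frequency $k'$, we get
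\[
\mathsf m(k')\les N^{-4-2\alpha}\sum_{|\ell|\les N}\frac{N^3\log N}{\jb\ell\jb{k'-\ell}}\les N^{-2\alpha}\log N .
\]
By \eqref{conv}, the contribution is $\OO(N^{-2\alpha}\log N)$.

\medskip
All eight terms satisfy the required bound, and Proposition \ref{PROP:key} is proved. \qed

\section{Singularity at the threshold}\label{S:sing}

We now prove Theorem \ref{THM:3}. Let $\eta$ be small and $\kappa=\frac12-s\in[0,\frac\eta4)$. In this section $z$ is the untruncated free wave \eqref{free}, and $Z_0=1$. We use the standard bounds for Wick powers (see \cite{OPT}). For $i\le3$, the field $Z_i$ is stationary and lies in the $i$th Wiener chaos. For any $\eta'\in(3\kappa,\eta)$,
\begin{equation}\label{Z}
\E|\widehat Z_i(t,n)|^2\les\jb n^{-3+2\eta'},\qquad Z_i\in L^\infty B^{-\eta'}_{\infty,\infty}\quad\text{almost surely.}
\end{equation}

\begin{remark}\label{REM:LWP}
We have $\|Z_iF\|_{H^{-\eta}}\les\|F\|_{H^{1/4}}$ and $\|w^2\|_{H^{1/4}}\les\|w\|_{H^{1-\eta}}^2$. Also $\|w^3\|_{L^1L^2}=\|w\|_{L^3L^6}^3$. By the energy estimate and \eqref{Str} with $q=3$, equation \eqref{wick} can be solved by contraction in a small ball of $\EE^{1-\eta}\cap L^3L^6$, for a random positive time.
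\end{remark}

\subsection{A quartic statistic}
Fix $\theta\in(0,\frac\pi4)$ with $3T\sin\theta\le1$. Take $(\iota_1,\iota_2,\iota_3,\iota_4)=(+,+,-,-)$ and
\[
\xi_{1},\xi_2=(\cos\theta,\pm\sin\theta,0),\qquad\xi_3=(-1-\cos\theta,0,0),\qquad\xi_4=(1-\cos\theta,0,0).
\]
Then $\sum\xi_j=0$ and $\sum\iota_j|\xi_j|=0$, whereas $\sum\iota_j|\xi_j|^{2s+1}<0$ by strict convexity. Fix $r>0$ so small that the last inequality persists on the closed balls $\bar B(\xi_j,2r)$, and that the eight balls $\bar B(\pm\xi_j,2r)$ are disjoint and avoid $0$.

For large dyadic $N$, let $\Pi_j$ have symbol $q_j(n)=\chi((n/N-\xi_j)/r)$. For a free wave $y$, put
\[
y_j=\tfrac12\Pi_j(y-i\iota_jD^{-1}\dt y),\qquad X_N(y)=N^{2-4\kappa}\int y_1y_2y_3y_4 .
\]
Thus $y_j$ is the part of $y$ spanned by the $e_{n,\iota_j}$, localized near $N\xi_j$. The fields $z_1,\dots,z_4$ are independent, and $z_j$ has independent coefficients of variance $O(N^{-3+2\kappa})$. Write $\Omega=\sum\iota_j\jb{n_j}$ and
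\[
\omega(n_1,\dots,n_4)=1_{\{n_1+\dots+n_4=0\}}\Big|\int_Ie^{it\Omega}dt\Big|^2\prod_jq_j(n_j).
\]

\begin{lemma}\label{LEM:res}
If $r$ is small enough, then $\sum\omega\sim N^8$ for large $N$.
\end{lemma}

\begin{proof}
For the upper bound, fix $n_3,n_4$ and apply \eqref{count} to $(n_1,n_2)$.

For the lower bound, let $\mathbf e=(0,1,0)$. If $r$ is small, each step $(n_1,n_2)\mapsto(n_1+\mathbf e,n_2-\mathbf e)$ inside the balls increases $\Omega$ by an amount in $[\sin\theta,3\sin\theta]$. Put $r'=\frac1{20}r\sin\theta$. There are $\gtrsim N^9$ quadruples with sum zero and $|n_j-N\xi_j|\le r'N$ for $j\le3$. They satisfy $|\Omega|\le6r'N+4$. From each of them, at most $rN/2$ steps forward or backward lead to a quadruple with $|\Omega|\le3\sin\theta\le1/T$ and all $q_j=1$. There $\omega\ge T^2/4$. Each such quadruple is reached from $O(N)$ starting points.
\end{proof}

It follows that $\E X_N(z)=0$ and $\E|X_N(z)|^2\les N^{4-8\kappa}N^{-12+8\kappa}N^8=1$. If $N_*$ is a large power of $2$, the variables $X_{N_*^m}(z)$, $m\ge1$, involve disjoint sets of modes and are independent. Let $\Sigma$ be the set of values $\vec y(T)$ of free waves $y$ such that
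\begin{equation}\label{Ces}
\frac1J\sum_{m=1}^JX_{N_*^m}(y)\longrightarrow0\qquad\text{as }J\to\infty .
\end{equation}
Since $\vec z(T)$ has law $\muu_s$, the strong law of large numbers gives $\muu_s(\Sigma)=1$.

Let $w$ be as in Theorem \ref{THM:3}, and let $\phi$ be the free wave with $\vec\phi(T)=\vec w(T)$.

\begin{proposition}\label{PROP:shift}
There are deterministic real numbers $m_N\gtrsim N^{2\kappa}$ such that, almost surely and for every such $w$,
\[
X_N(z+\phi)-X_N(z)+im_N\longrightarrow0\qquad\text{as }N\to\infty.
\]
\end{proposition}

Theorem \ref{THM:3} follows at once. Indeed, $z$ satisfies \eqref{Ces} almost surely, so $z+\phi$ does not. This means that $\vec u(T)\notin\Sigma$.

\subsection{Proof of Proposition \ref{PROP:shift}}
We write $a\preceq b$ if $a\les N^{C\eta}b$ with an absolute constant $C$. When a second dyadic scale $L$ is present, we also allow a factor $L^{C\eta}$. In pathwise estimates the implicit constant may depend on $z$ and $w$. Moment bounds become almost sure bounds by the Borel--Cantelli lemma, and the exceptional sets will depend only on $z$. For example, $\|z_j\|_{L^\infty}\preceq1$ by \eqref{sup}.

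The nonlinearity in \eqref{wick} is $\mathcal N=\sum_{i=0}^3Z_iF_i$, where
\[
F_3=1,\qquad F_2=3w,\qquad F_1=3w^2+\lambda,\qquad F_0=w^3+\lambda w .
\]
A power of $w$ at frequency $L\gg1$ has a factor of frequency $\gtrsim L$. Use Bernstein's inequality on that factor, and $H^{1-\eta}\subset L^{6/(1+2\eta)}$ on the others. This gives
\begin{equation}\label{F}
\|P_LF_i\|_{L^\infty L^1}\preceq L^{-1},\quad\|P_LF_i\|_{L^\infty L^{4/3}}\preceq L^{-\frac34},\quad\text{and}\quad\|P_LF_i\|_{L^\infty L^2}\preceq L^{-\frac12}\ \text{ if }i\ge1 .
\end{equation}
By Duhamel's formula, $\phi_j=\mathcal L_j\mathcal N$, where
\[
\mathcal L_jF(t)=\int_I\mathcal U_j(t-t')F(t')dt',\qquad\mathcal U_j(t)=-\frac{\iota_j}{2i}e^{i\iota_jtD}D^{-1}\Pi_j .
\]
Also $\|\phi_j\|_{L^\infty L^2}\preceq N^{-1}$, because $\vec w(T)\in\vec H^{1-\eta}$. We expand $X_N(z+\phi)$ according to the number of factors $\phi_j$. Below, $\{a,b,c,d\}=\{1,2,3,4\}$.

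\medskip\noindent
$\bullet$ \textbf{Step 1: three or four factors.} We claim that $\|\phi_j\|_{L^4}\preceq N^{-9/16}$. By \eqref{Str} with $q=4$ and its dual, $\|\mathcal L_jF\|_{L^4}\les\|\Pi_jF\|_{L^{4/3}}$. By \eqref{Z} and \eqref{F}, the term $F_0$ and the terms $Z_iP_LF_i$ with $L>N^{3/4}$ satisfy the claim in total.

For $i\ge1$, let $F_i^{\rm lo}=\sum_{L\le N^{3/4}}P_LF_i$. Then $\sup_t\sum_\ell|\widehat{F_i^{\rm lo}}(t,\ell)|\preceq N^{3/4}$ by \eqref{F}. By \eqref{Z}, the field $\mathcal U_j(t-t')(Z_i(t')e^{i\ell\cdot x})$ has pointwise second moment $\preceq N^{-2}$, uniformly in $\ell$. Using \eqref{sup} with large $p$, we get almost surely
\[
\int_I\max_{|\ell|\le N}\big\|\mathcal U_j(t-t')(Z_i(t')e^{i\ell\cdot x})\big\|_{L^\infty_{t,x}}dt'\preceq N^{-1}.
\]
Hence $\|\mathcal L_j(Z_iF_i^{\rm lo})\|_{L^\infty}\preceq N^{-1/4}$. The $L^2$ norm of this function is $\preceq N^{-1}$, since $Z_iF_i^{\rm lo}$ is bounded in $L^\infty H^{-\eta}$. Its $L^4$ norm is therefore $\preceq N^{-5/8}$, and the claim follows.

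By H\"older's inequality, the terms with three factors are $\preceq N^{2-1-9/8}=N^{-1/8}$. The term with four factors is $\preceq N^{2-9/4}=N^{-1/4}$.

\medskip\noindent
$\bullet$ \textbf{Step 2: two factors.} Consider the matrix $\mathcal M(n,m)=\int z_az_b\,e_{n,\iota_c}e_{m,\iota_d}$, indexed by the supports of $q_c$ and $q_d$. Conditionally on $z_b$, it is a centered Gaussian matrix. For such a $d_1\times d_2$ matrix, \cite[Theorem 4.1.1]{Tr} states that
\[
\E\|\mathcal M\|\le\big(2\log(d_1+d_2)\max(\|\E\mathcal M^*\mathcal M\|,\|\E\mathcal M\mathcal M^*\|)\big)^{1/2}.
\]
Let $v$ be a unit vector and $\tilde v=\sum_mv_me_{m,\iota_d}$. We have $|n_a+n|\sim N$ on the supports of $q_a$ and $q_c$. So \eqref{count} gives
\[
\E\big[|\mathcal Mv|^2\,\big|\,z_b\big]\les N^{-3+2\kappa}\sum_{n_a,n}\Big|\int z_b\tilde v\,e_{n_a,\iota_a}e_{n,\iota_c}\Big|^2\les N^{-1+2\kappa}\|z_b\|_{L^\infty}^2 .
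\]
The same holds for the transpose. Therefore $\|\mathcal M\|\preceq N^{-1/2}$ almost surely. The terms with two factors are $\preceq N^2N^{-1/2}N^{-2}=N^{-1/2}$.

\medskip\noindent
$\bullet$ \textbf{Step 3: one factor.} These terms add up to $\int Y\mathcal N$, where $Y$ is defined by
\[
\int YF=N^{2-4\kappa}\sum_{d=1}^4\int z_az_bz_c\,\mathcal L_dF\qquad\text{for all }F.
\]
The field $Y$ lies in the third Wiener chaos, is stationary in $x$, and has frequency $\sim N$. By Lemma \ref{LEM:res}, $\E|Y(t',x)|^2\preceq N^4N^{-2}N^{-9}N^8=N$. Thus $\|Y\|_{L^\infty}\preceq N^{1/2}$ by \eqref{sup}.

We claim that, for $0\le i\le3$, $t'\in I$ and any fixed $C_0$,
\begin{equation}\label{var}
\operatorname{Var}\widehat{YZ_i}(t',\ell)\preceq N^{-1}\qquad\text{for }|\ell|\le C_0N .
\end{equation}
We use induction on $i$ and the Gaussian Poincar\'e inequality $\operatorname{Var}F\le\E|\dd F[g']|^2$, where $g'$ is now an independent copy of all the coordinates. When the derivative falls on $Y$, we obtain terms
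\[
N^{2-4\kappa}\int z_a'z_bz_c\,\mathcal U_d(t-t')\big(Z_i(t')e^{-i\ell\cdot x}\big).
\]
Take the expectation in $g'$ first, and then use \eqref{Z}. The second moment is $\preceq N^4N^{-3}N^{-2}=N^{-1}$. When the derivative falls on $Z_i$, it produces $iz'Z_{i-1}$, where $i$ is the index. The second moment is then at most a constant times
\[
\sum_n\jb n^{-3+2\kappa}\,\E|\widehat{YZ_{i-1}}(t',\ell-n)|^2 .
\]
Since $i-1<3$, the field $YZ_{i-1}$ has mean zero. By induction, the terms with $|n|\le2C_0N$ contribute $\preceq N^{-1}$. The terms with $|n|\sim L>2C_0N$ contribute $\preceq L^{-3}N$, by \eqref{Z} and the moment bounds on $\|Y\|_{L^\infty}$. Summing in $L$ proves \eqref{var}.

For $i\le2$, stationarity, \eqref{var} and \eqref{sup} (in $x$ only) give $\|P_L(YZ_i)\|_{L^1L^\infty}\preceq L^{3/2}N^{-1/2}$ for $L\le N$. For every $L$, this norm is also $\preceq N^{1/2}$ by \eqref{Z}. With the first bound in \eqref{F}, we obtain
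\[
\Big|\int YZ_iF_i\Big|\preceq\sum_{L\le N^{2/3}}L^{\frac12}N^{-\frac12}+\sum_{L>N^{2/3}}N^{\frac12}L^{-1+C\eta}\preceq N^{-\frac16}.
\]
For $i=3$, \eqref{var} with $\ell=0$ gives $|\int YZ_3-\E\int YZ_3|\preceq N^{-1/2}$.

It remains to compute the mean. We have
\[
\E[\widehat z_a(t,n)\widehat z(t',-n)]=\tfrac12q_a(n)\jb n^{-2s-2}e^{i\iota_a(t-t')\jb n}.
\]
For each $d$, Wick's theorem gives six equal pairings. Hence
\[
\E\int YZ_3=\frac{3i}8N^{2-4\kappa}\sum_{n_1,\dots,n_4}\omega\,\frac{\sum_d\iota_d\jb{n_d}^{2s+1}}{\prod_j\jb{n_j}^{2s+2}}=:-im_N .
\]
On the support of $\omega$, the numerator is negative and of size $N^{2-2\kappa}$. By Lemma \ref{LEM:res},
\[
m_N\sim N^{2-4\kappa}N^8N^{2-2\kappa}N^{-12+8\kappa}=N^{2\kappa}.
\]
All other terms are $\preceq N^{-1/8}$, and so tend to zero once $\eta$ is small. This proves Proposition \ref{PROP:shift}, and with it Theorem \ref{THM:3}. \qed

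\begin{thebibliography}{99}

\bibitem{Bo} J.~Bourgain, \emph{Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996).

\bibitem{Br} B.~Bringmann, \emph{Invariant Gibbs measures for the three-dimensional wave equation with a Hartree nonlinearity II: Dynamics}, J. Eur. Math. Soc. 26 (2024), 1933--2089.

\bibitem{BT} N.~Burq, N.~Tzvetkov, \emph{Probabilistic well-posedness for the cubic wave equation}, J. Eur. Math. Soc. 16 (2014).

\bibitem{Co} J.~Coe, \emph{Singular evolution of Gaussian measures under energy-critical and supercritical nonlinear Schr\"odinger equations}, arXiv:2611.03065.

\bibitem{CT} J.~Coe, L.~Tolomeo, \emph{Sharp quasi-invariance threshold for the cubic Szeg\H o equation}, arXiv:2404.14950.

\bibitem{DT} A.~Debussche, Y.~Tsutsumi, \emph{Quasi-invariance of Gaussian measures transported by the cubic NLS with third-order dispersion on $\mathbf T$}, arXiv:2002.04899.

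\bibitem{DNY} Y.~Deng, A.~Nahmod, H.~Yue, \emph{Random tensors, propagation of randomness, and nonlinear dispersive equations}, Invent. Math. 228 (2022).

\bibitem{GKO} M.~Gubinelli, H.~Koch, T.~Oh, \emph{Paracontrolled approach to the three-dimensional stochastic nonlinear wave equation with quadratic nonlinearity}, J. Eur. Math. Soc. 26 (2024), 817--874.

\bibitem{GOTW} T.~S.~Gunaratnam, T.~Oh, N.~Tzvetkov, H.~Weber, \emph{Quasi-invariant Gaussian measures for the nonlinear wave equation in three dimensions}, Probab. Math. Phys. 3 (2022); arXiv:1808.03158.

\bibitem{Kn} A.~Knezevitch, \emph{Qualitative quasi-invariance of low regularity Gaussian measures for the 1d quintic nonlinear Schr\"odinger equation}, arXiv:2502.17094.

\bibitem{Nu} D.~Nualart, \emph{The Malliavin calculus and related topics}, 2nd ed., Springer, 2006.

\bibitem{OP} T.~Oh, O.~Pocovnicu, \emph{A remark on almost sure global well-posedness of the energy-critical defocusing nonlinear wave equations in the periodic setting}, Tohoku Math. J. 69 (2017).

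\bibitem{OPT} T.~Oh, O.~Pocovnicu, N.~Tzvetkov, \emph{Probabilistic local Cauchy theory of the cubic nonlinear wave equation in negative Sobolev spaces}, Ann. Inst. Fourier 72 (2022), 771--830.

\bibitem{OT} T.~Oh, N.~Tzvetkov, \emph{Quasi-invariant Gaussian measures for the two-dimensional defocusing cubic nonlinear wave equation}, J. Eur. Math. Soc. 22 (2020).

\bibitem{Ra} R.~Ramer, \emph{On nonlinear transformations of Gaussian measures}, J. Funct. Anal. 15 (1974).

\bibitem{STX} P.~Sosoe, W.~J.~Trenberth, T.~Xian, \emph{Quasi-invariance of fractional Gaussian fields by the nonlinear wave equation with polynomial nonlinearity}, Differential Integral Equations 33 (2020); arXiv:1906.02257.

\bibitem{Tr} J.~A.~Tropp, \emph{An introduction to matrix concentration inequalities}, Found. Trends Mach. Learn. 8 (2015).

\bibitem{Tz} N.~Tzvetkov, \emph{Quasiinvariant Gaussian measures for one-dimensional Hamiltonian partial differential equations}, Forum Math. Sigma 3 (2015).

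\end{thebibliography}

\end{document}
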